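\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\py}{\mathrm{pyth}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Algebraic extensions of pythagorean fields]{Pythagoras numbers of algebraic extensions of pythagorean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local-global principle for sums of two squares in an arbitrary algebraic extension $L$ of a pythagorean field. It gives $p(L)\le 3$ and decides when equality holds. For a function field $E$ over a Hilbertian field, we obtain the exact pythagoras number of every finite extension of $E_\py$ in terms of a finite Galois group. We also construct a field $K$ with $p(K)=2$ and $p(K(X))\ge 5$.
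\end{abstract}

\maketitle

\section{Introduction}

The \textit{pythagoras number} $p(F)$ of a field $F$ is the least $n\le\infty$ such that $n$ squares suffice to write any sum of squares in $F$. The fields with $p(F)=1$ are the \textit{pythagorean} fields, and the \textit{pythagorean closure} $E_\py$ is the smallest pythagorean extension of $E$ in an algebraic closure. The \textit{level} $s(F)$ is the least number of squares with sum $-1$, and $F$ is \textit{real} if there is no such sum.

Let $E$ be a number field, or a field of characteristic not $2$ that is finitely generated and transcendental over a subfield. Let $K/E$ be a Galois extension with $K$ pythagorean, and let $L/K$ be finite and not purely inseparable. Grimm and Leep \cite[Theorems 3.4 and 5.3]{GL} proved that $p(L)\ge 2$. For number fields they found the exact value $p(L)=2$, using the Hasse--Minkowski theorem. For function fields they left the value undetermined.

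Our main results (Theorems \ref{main} and \ref{mainII}) determine it. The first holds for \textit{every} pythagorean field $K$ and every algebraic extension $L/K$. It states that a nonzero sum of squares $\sigma\in L$ is a sum of two squares if and only if the following condition holds:
\begin{equation}\tag{V}\label{V}
w(\sigma)\in 2wL\ \text{ for every valuation $w$ on $L$ with } -1\notin (Lw)^2 .
\end{equation}
Here $wL$ is the value group and $Lw$ the residue field. It follows that three squares always suffice. When $K$ is algebraic over $\mathbb Q$, condition \eqref{V} is automatic, and we recover the bound $p(L)\le2$ of \cite[Theorem 3.4]{GL}.

The second result concerns $K=E_\py$, where $E$ is a real function field over a Hilbertian field. This includes all real function fields over $\mathbb Q$, and all real function fields in at least two variables over any field. We show that a condition on a finite Galois group decides between $p(L)=2$ and $p(L)=3$. For example, if $L/K$ is defined by a polynomial whose Galois group is the full symmetric group, then $p(L)=3$ exactly when this polynomial has at least four nonreal roots for some ordering of $K$.

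One might hope that the resulting sharp inequality $p(L)\le p(K)+2$ holds for finite extensions of all fields $K$. In Section 5 we show that it fails for $p(K)=2$. The same construction gives a field with $p(K(X))>p(K)+2$. The existence of such a field is recorded as an open question in \cite[Section 2]{BDGMZ}; see also \cite[Section 1]{BZ}. We do not determine the best bound for $p(L)$ when $p(K)\ge2$.

The classical bound for finite extensions is Pfister's inequality $p(L)\le[L:K]\,p(K)$ \cite[Chapter 7, Proposition 1.13]{Pf}. Bounds that depend on the transcendence degree or the cohomological dimension are surveyed in \cite{BDGMZ}. Valuation criteria for sums of squares in function fields of curves over henselian fields are used in \cite{BGV} and \cite{BDGMZ}, and Becher and Zaninelli \cite{BZ} bound pythagoras numbers through the units of B\'ezout subrings. We work with the real holomorphy ring \cite{B}, and compare projective modules with topological bundles in the manner of Swan \cite{Sw}. The construction in Section 5 follows Merkurjev's method of iterated function fields, which Hoffmann \cite{Ho} applied to pythagoras numbers.

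We write $F^2$ for the set of squares in $F$, $\sum F^2$ for the set of their sums, and $i$ for a square root of $-1$. Valuations may have any rank and may be trivial, and $\mathcal O_w$ is the valuation ring of $w$. A function field over $k$ is a finitely generated transcendental extension of $k$. We often use that the nonzero sums of two squares form a group, and that $w(x^2+y^2)\in 2wF$ when $-1\notin(Fw)^2$ and $(x,y)\ne(0,0)$. Standard facts on quadratic forms, real algebra and Hilbertian fields are taken from \cite{La}, \cite{BCR} and \cite{FJ}.

\section{Some general results}

The proof of Theorem \ref{main} needs three independent lemmas. The first treats one valuation at a time.

\begin{lemma}\label{local}
Let $L$ be a field with $-1\notin L^2$, and let $\sigma\in L^\times$ satisfy \eqref{V}. Let $w$ be a valuation on $L$ with residue characteristic $0$. Then $w(\sigma)=w(x^2+y^2)$ for some $x,y\in L$.
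\end{lemma}

\begin{proof}
Let $\Delta$ be the smallest convex subgroup of $wL$ that contains $w(j^2+1)$ for all $j\in\mathcal O_w$. Let $w'$ be the coarsening of $w$ with value group $wL/\Delta$. If $w'(j^2+1)>0$ for some $j\in L$, then $w(j^2+1)>0$, so $j\in\mathcal O_w$ and $w(j^2+1)\in\Delta$, a contradiction. Thus $-1\notin(Lw')^2$, and \eqref{V} gives $w(\sigma)=w(z^2)+\delta$ with $z\in L^\times$ and $\delta\in\Delta$. Since $\delta\equiv-\delta \bmod 2wL$, we may take $\delta\ge0$. If $\delta=0$, we are done.

Otherwise $0<\delta\le n\,w(j^2+1)$ for some $n\in\mathbb N$ and some $j\in\mathcal O_w$, which is then a unit. Replacing $j$ by $(j^2-1)/(2j)$ replaces $j^2+1$ by $(j^2+1)^2/(4j^2)$, and so doubles its value. Hence we may assume that $w(j^2+1)>\delta$. Choose $r\in L$ with $w(r)=\delta$. Then $(j+r)^2+1=(j^2+1)+2jr+r^2$ has value $\delta$, and we take $x=z(j+r)$ and $y=z$.
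\end{proof}

\begin{lemma}\label{identity}
For each $d\ge1$ there exist $P,Q_0,Q_1\in\mathbb Z[U_1,\dots,U_d]$ such that $P$ is symmetric, $Q_0$ and $Q_1$ are symmetric in $U_2,\dots,U_d$, and
\[P=Q_0^2-U_1Q_1^2,\qquad P(1,\dots,1)<0.\]
\end{lemma}

\begin{proof}
Put $U_j=S_j^2$ with indeterminates $S_j$, and let
\[P=\prod_{e\in\{\pm1\}^d}\bigl(e_1S_1+\dots+e_dS_d-(d-1)\bigr).\]
This product is symmetric, and even in each $S_j$. The product of the factors with $e_1=1$ is symmetric and even in $S_2,\dots,S_d$, so it has the form $Q_0+S_1Q_1$ with $Q_0,Q_1$ as required. The remaining factors have product $Q_0-S_1Q_1$. At $S_1=\dots=S_d=1$, one factor equals $1$ and the other $2^d-1$ factors are negative.
\end{proof}

\begin{lemma}\label{bundles}
Let $\mathcal Y\to\mathcal X$ be a continuous map of compact Hausdorff spaces with finite fibres. Assume that the functions without zeros are dense in $C(\mathcal X,\mathbb C)$. Then every complex line bundle on $\mathcal Y$ has a section without zeros.
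\end{lemma}

\begin{proof}
The assumption is equivalent to $\mathcal X$ having covering dimension at most $1$ \cite[Proposition 1.7]{Ri}. That is, every open cover of $\mathcal X$ has a finite open refinement in which no point lies in three members.

Let an open cover of $\mathcal Y$ be given. For $x\in\mathcal X$, choose disjoint open neighbourhoods of the points above $x$, each inside a member of the cover. Since the map is closed, their union contains the preimage of an open neighbourhood of $x$. Refine the resulting cover of $\mathcal X$ as above. The preimage of each member is then a finite disjoint union of open sets, each inside a member of the given cover, and no point of $\mathcal Y$ lies in three of all these sets. Thus $\mathcal Y$ has covering dimension at most $1$. Hence the \v Cech group $H^2(\mathcal Y,\mathbb Z)$, which classifies complex line bundles, is zero.
\end{proof}

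\section{Algebraic extensions of pythagorean fields}

Until Theorem \ref{main}, we let $K$ be a real pythagorean field and $L/K$ an algebraic extension with $i\notin L$. We write $\gamma\mapsto\bar\gamma$ for the conjugation of $L(i)/L$.

Let $H$ be the real holomorphy ring of $K$. It consists of the $a\in K$ for which there is an $n\in\mathbb N$ with $-n\le a\le n$ in all orderings. It contains $\mathbb Q$, has quotient field $K$, and is integrally closed. If $a,b\in H$ are not both zero and $r^2=a^2+b^2$, then $a/r,b/r\in H$ and $r=a(a/r)+b(b/r)$. Thus $aH+bH=rH$, and $H$ is a B\'ezout domain.

Let $B$ and $A$ be the integral closures of $H$ in $L$ and in $L(i)$, so that $A=B\oplus Bi$. The integral closure of a Pr\"ufer domain in an algebraic extension of its quotient field is a Pr\"ufer domain \cite[Theorem 101]{Ka}. So in $A$ and in $B$, nonzero finitely generated ideals are invertible, and localizations at prime ideals are valuation rings.

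Let $\mathcal X$ be the set of ring homomorphisms $x:H\to\mathbb R$, with the topology of pointwise convergence. If $-n\le a\le n$ in all orderings, then $n\pm a$ are squares in $H$, and so $|x(a)|\le n$. Hence $\mathcal X$ is a compact Hausdorff space. By the Stone--Weierstrass theorem, the image of $H$ is dense in $C(\mathcal X,\mathbb R)$.

\begin{lemma}\label{H}
The following statements hold.
\begin{enumerate}
\item If $a\in H$ and $x(a)>0$ for all $x\in\mathcal X$, then $a\in H^\times\cap K^2$.
\item The functions without zeros are dense in $C(\mathcal X,\mathbb C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By compactness there is an $n$ with $x(a)>1/n$ for all $x$. Each ordering of $K$ defines a point $b\mapsto\sup\{q\in\mathbb Q\mid q<b\}$ of $\mathcal X$. Hence $a>1/n$ in every ordering. So $a^{-1}\in H$ and $a\in\sum K^2=K^2$.

(2) It suffices to approximate $a+bi$, where $a,b\in H$ are not both zero. With $r$ as above, we have $a+bi=re$, where $r$ is real-valued and $e=a/r+(b/r)i$ has absolute value $1$ on $\mathcal X$. For $\varepsilon>0$, the function $(r+\varepsilon i)e$ has no zero, and its distance from $a+bi$ is $\varepsilon$.
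\end{proof}

When $L/K$ is finite, we let $\mathcal T$ be the space of ring homomorphisms $t:B\to\mathbb C$ with $t|_H\in\mathcal X$, again with pointwise convergence. Complex conjugation gives an involution $t\mapsto\bar t$ of $\mathcal T$. For $\gamma=\alpha+\beta i\in A$, put $\hat\gamma(t)=t(\alpha)+t(\beta)i$. Then $\gamma\mapsto\hat\gamma$ is a ring homomorphism $A\to C(\mathcal T,\mathbb C)$, and
\begin{equation}\label{norm}
t(\gamma\bar\gamma)=\hat\gamma(t)\,\overline{\hat\gamma(\bar t)}.
\end{equation}
For $\beta\in B$, let $\chi_\beta\in H[Y]$ be its characteristic polynomial for $L/K$.

\begin{lemma}\label{T}
Assume that $[L:K]=d<\infty$.
\begin{enumerate}
\item For $x\in\mathcal X$ and $\beta\in B$, the complex roots of $x(\chi_\beta)$ are the numbers $t(\beta)$ with $t|_H=x$. The space $\mathcal T$ is compact, and $\mathcal T\to\mathcal X$ has finite fibres.
\item If $\gamma\in A$ and $\hat\gamma$ has no zero, then $\gamma\in A^\times$.
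\item The image of $A$ is dense in $C(\mathcal T,\mathbb C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each such $t(\beta)$ is a root. Conversely, $x$ extends to a complex-valued homomorphism on the integral closure of $H$ in an algebraic closure of $K$. Its composites with the $d$ embeddings of $L$ over $K$ give all the roots. As the coefficients of $\chi_\beta$ are bounded on $\mathcal X$, each $\beta$ is bounded on $\mathcal T$, and so $\mathcal T$ is compact. A $\mathbb Q$-vector space is not a finite union of proper subspaces, so any finitely many points of $\mathcal T$ are separated by a single $\beta\in B$. Hence a fibre has at most $d$ points.

(2) By \eqref{norm}, the element $\beta=\gamma\bar\gamma$ has no zero on $\mathcal T$. By (1), $\chi_\beta(0)$ has no zero on $\mathcal X$. Lemma \ref{H} (1), applied to its square, shows that $\chi_\beta(0)$ is a unit. It is divisible by $\beta$ in $B$, so $\gamma\in A^\times$.

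(3) The image of $A$ is a $\mathbb Q(i)$-algebra that separates points. By interpolation, it approximates any function on a finite subset of $\mathcal T$. Let $g\in C(\mathcal T,\mathbb C)$ and $\varepsilon>0$. For each $x\in\mathcal X$ there is thus a $\gamma_x\in A$ with $|\hat\gamma_x-g|<\varepsilon$ above $x$, and hence above a neighbourhood of $x$. Take a finite partition of unity $(\varphi_j)$ on $\mathcal X$ subordinate to these neighbourhoods. Then $\sum_j\varphi_j\hat\gamma_{x_j}$ is within $\varepsilon$ of $g$. It lies in the closure of the image of $A$, because the $\varphi_j$ can be approximated by elements of $H$.
\end{proof}

\begin{proposition}\label{bezout}
The ring $A$ is a B\'ezout domain.
\end{proposition}

\begin{proof}
A directed union of B\'ezout domains is B\'ezout, so we may assume that $L/K$ is finite. Let $I=(\alpha_1,\dots,\alpha_n)$ be a nonzero ideal, and choose $\beta_j\in I^{-1}$ with $\sum_j\alpha_j\beta_j=1$. The matrix $e=(\beta_j\alpha_l)_{j,l}$ over $A$ is idempotent of trace $1$. So the images of the matrices $\hat e(t)$ form a line bundle on $\mathcal T$. By Lemmas \ref{bundles}, \ref{H} and \ref{T}, there is a continuous $g:\mathcal T\to\mathbb C^n\setminus\{0\}$ with $\hat eg=g$.

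Choose $v\in A^n$ with $\hat v$ so close to $g$ that $\hat e\hat v$ has no zero. We have $ev=(\beta_1\mu,\dots,\beta_n\mu)$, where $\mu=\sum_l\alpha_lv_l\in I$. Choose $\lambda_j\in A$ with $\hat\lambda_j$ close to the complex conjugate of $\widehat{\beta_j\mu}$. Then $\sum_j\lambda_j\beta_j\mu$ has no zero on $\mathcal T$, so it is a unit. Thus $\mu I^{-1}=A$, and $I=\mu A$.
\end{proof}

\begin{proposition}\label{units}
Every $u\in B^\times\cap\sum L^2$ is a sum of two squares in $L$.
\end{proposition}

\begin{proof}
We may assume that $[L:K]=d<\infty$. If $t=\bar t$, then $B_{\ker t}$ is a valuation ring whose residue field embeds in $\mathbb R$ through $t$. The terms of a representation of $u$ as a sum of squares lie in this ring, and so $t(u)>0$. Hence the function $h(t)=t(u)/|t(u)|$ satisfies $h(\bar t)=\overline{h(t)}$, and $h(t)=1$ when $t=\bar t$.

Let $\mathcal Y$ be the quotient of $\mathcal T$ by conjugation. The quotient of $\mathcal T\times\mathbb C$ by $(t,z)\sim(\bar t,\overline{h(t)}z)$ is a complex line bundle on $\mathcal Y$. Its sections are the continuous functions $g$ with $g(\bar t)=\overline{h(t)}g(t)$. Local triviality is clear where $t\ne\bar t$, and near a point with $t=\bar t$ it follows from the section $1+h$. By Lemma \ref{bundles} there is a section $g$ without zeros, which we scale so that $|g(t)|^2=|t(u)|$. Then
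\[g(t)\,\overline{g(\bar t)}=t(u)\quad\text{for all }t\in\mathcal T.\]

Let $P,Q_0,Q_1$ be as in Lemma \ref{identity}. Choose $\varepsilon>0$ such that $P(z_1,\dots,z_d)$ has negative real part whenever all $|z_j-1|<\varepsilon$. By Lemma \ref{T} and \eqref{norm}, we can approximate $g$ by some $\gamma\in A^\times$ so closely that $u_1=u/(\gamma\bar\gamma)\in B$ satisfies $|t(u_1)-1|<\varepsilon$ for all $t$.

Let $u_1,\dots,u_d$ be the roots of $\chi_{u_1}$, with multiplicities. By the symmetry properties of the three polynomials,
\[c=P(u_1,\dots,u_d)\in H,\qquad q_j=Q_j(u_1,\dots,u_d)\in L\quad(j=0,1).\]
Lemma \ref{T} (1) gives $x(c)<0$ for all $x\in\mathcal X$. By Lemma \ref{H} (1), we have $c=-r^2$ with $r\in K^\times$. Therefore
\[u_1q_1^2=q_0^2+r^2.\]
The right side is nonzero because $i\notin L$. So $u_1$ is a sum of two squares, and so is $u=u_1\gamma\bar\gamma$.
\end{proof}

We can now prove the local-global principle.

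\begin{theorem}\label{main}
Let $K$ be any pythagorean field and $L/K$ any algebraic extension. A nonzero $\sigma\in\sum L^2$ is a sum of two squares in $L$ if and only if $w(\sigma)\in2wL$ for every valuation $w$ on $L$ with $-1\notin(Lw)^2$. Moreover $p(L)\le3$, and $s(L)\le2$ if $L$ is nonreal.
\end{theorem}

\begin{proof}
Condition \eqref{V} is necessary. If $-1\in L^2$, then every sum of squares is a sum of two squares, and there is nothing more to prove. So assume that $i\notin L$. Then $K$ is real, and the results above apply.

Suppose that $\sigma$ satisfies \eqref{V}. Let $\mathcal V$ be the set of valuations $w$ on $L(i)$ with $H\subseteq\mathcal O_w$, up to equivalence. We have $A=\bigcap_{w\in\mathcal V}\mathcal O_w$. The set $\mathcal V$ is quasi-compact for the topology generated by the sets $\{w\mid w(\xi)\ge0\}$ \cite[Chapter VI, Theorem 40]{ZS}. For $\gamma\in L(i)^\times$, put
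\[\gamma^*=\sigma/\bar\gamma,\qquad W(\gamma)=\{w\in\mathcal V\mid w(\gamma)=w(\gamma^*)\}.\]
Then $\gamma^{**}=\gamma$. The sets $W(\gamma)$ are open, and they cover $\mathcal V$ by Lemma \ref{local}.

We claim that for any $\gamma,\delta$ there is a $\mu$ with $W(\gamma)\cup W(\delta)\subseteq W(\mu)$. By Proposition \ref{bezout}, any $\xi,\eta\in L(i)^\times$ generate a principal fractional ideal $\zeta A$. For every $w\in\mathcal V$, the values of $\zeta$ and $\xi\eta/\zeta$ are the minimum and the maximum of $w(\xi)$ and $w(\eta)$. The median of three values can be expressed by minima and maxima. Hence there is a $\mu\in L(i)^\times$ with
\[w(\mu)=\med\bigl(w(\gamma),w(\gamma^*),w(\delta)\bigr)\quad\text{for all }w\in\mathcal V.\]
Apply this to the conjugate of $w$ and subtract from $w(\sigma)$. We obtain
\[w(\mu^*)=\med\bigl(w(\gamma^*),w(\gamma),w(\delta^*)\bigr).\]
The two medians agree if $w(\gamma)=w(\gamma^*)$, and also if $w(\delta)=w(\delta^*)$. This proves the claim.

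By quasi-compactness, $W(\mu)=\mathcal V$ for some $\mu$. Then $\sigma/(\mu\bar\mu)\in B^\times\cap\sum L^2$, and Proposition \ref{units} shows that $\sigma$ is a sum of two squares.

The element $-1$ always satisfies \eqref{V}. So every nonreal algebraic extension of $K$ has level at most $2$, and hence pythagoras number at most $3$. Finally, let $L$ be real and $0\ne\sigma\in\sum L^2$. In the nonreal quadratic extension $L(\sqrt{-\sigma})$ we can write
\[-1=(x_1+y_1\sqrt{-\sigma})^2+(x_2+y_2\sqrt{-\sigma})^2\]
with $x_j,y_j\in L$. Then $x_1y_1+x_2y_2=0$ and $\sigma(y_1^2+y_2^2)=1+x_1^2+x_2^2\ne0$. It follows that
\[\sigma(y_1^2+y_2^2)^2=y_1^2+y_2^2+(x_1y_2-x_2y_1)^2.\qedhere\]
\end{proof}

\begin{corollary}
Let $K$ be a pythagorean field. Assume that all orderings of $K$ are archimedean, or that $K$ has only one ordering. Then $p(L)\le2$ for every algebraic extension $L/K$.
\end{corollary}

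\begin{proof}
Let $w$ be a valuation on $L$ with $-1\notin(Lw)^2$. The residue field $Kw$ is pythagorean and does not contain $i$, so it is real. In the first case $w$ is therefore trivial on $K$, and hence on $L$. In the second case $K=K^2\cup-K^2$, so $wK$ is $2$-divisible. Since $wL/wK$ is a torsion group, $wL$ is also $2$-divisible. In both cases \eqref{V} holds for every $\sigma$.
\end{proof}

\section{Pythagorean closures of function fields}

We first record what Theorem \ref{main} gives for all the fields considered in \cite{GL}.

\begin{corollary}\label{twothree}
Let $E$ be a number field, or a function field of characteristic not $2$ over any field. Let $K/E$ be a Galois extension with $K$ pythagorean, and let $L/K$ be finite and not purely inseparable. Then $p(L)=2$ if every nonzero $\sigma\in\sum L^2$ satisfies \eqref{V}, and $p(L)=3$ otherwise. In particular, $p(L)=2$ if $K$ is nonreal.
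\end{corollary}

\begin{proof}
We have $p(L)\ge2$ by \cite[Theorems 3.4 and 5.3]{GL}. The rest is Theorem \ref{main}.
\end{proof}

\noindent
Remark: The corollary holds for every Hilbertian field $E$ of characteristic not $2$. By Weissauer's theorem \cite[Theorem 13.9.1]{FJ}, a proper finite separable extension of $K$ is then Hilbertian, and hence not pythagorean. Its finite extensions are not pythagorean either, by \cite[Chapter VIII, Theorem 5.7]{La}.

\medskip

We now turn \eqref{V} into a finite condition. Let $N/F$ be a finite Galois extension in characteristic $0$, with group $Z$ and with $i\in N$. A \textit{real involution} is an element of order two whose fixed field is real. It sends $i$ to $-i$. An ordering of $F$ with real closure $R$ determines a conjugacy class in $Z$, by restricting the conjugation of $R(i)/R$ along the $F$-embeddings $N\to R(i)$. The union of these classes is the set of real involutions. For a subgroup $Z'$ of $Z$, the number of extensions of the ordering to $N^{Z'}$ is the number of fixed points on $Z/Z'$ of a member of its class.

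Let $L/K$ be a finite extension with $K$ real. Let $N$ be the Galois closure of $L(i)/K$, and put $G=\gal(N/K)$ and $S=\gal(N/L)$. For a subgroup $Z$ of $G$, let $J(Z)$ be the set of real involutions in $Z$ that have no fixed point on $Z/(Z\cap S)$. We say that $L/K$ \textit{satisfies $(*)$} if $G$ has a subgroup $Z$ such that
\begin{enumerate}
\item[(a)] $Z\cap S$ does not fix $i$, and
\item[(b)] no subgroup of index two in $Z$ contains $J(Z)$.
\end{enumerate}
In that case $J(Z)\ne\emptyset$, since the stabilizer of $i$ has index two in $Z$.

\begin{proposition}\label{necessary}
Let $K$ be a real pythagorean field and $L/K$ a finite extension with $p(L)=3$. Then $L/K$ satisfies $(*)$.
\end{proposition}

\begin{proof}
By Theorem \ref{main}, there are a valuation $w$ on $L$ with $-1\notin(Lw)^2$ and a nonzero sum of squares whose value is not in $2wL$. Hence $Lw$ is nonreal, whereas $Kw$ is real and pythagorean. Extend $w$ to an algebraic closure, and let $K'$ be the corresponding henselization of $K$. Then $K'L$ is the henselization of $L$. By Hensel's lemma, $K'$ is real and pythagorean and $K'L$ is nonreal. Also $i\notin K'L$.

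The group $Z=\gal(K'N/K')$, viewed in $G$, therefore satisfies (a). The involutions attached to the orderings of $K'$ lie in $J(Z)$, because no ordering extends to $K'L$. A subgroup of index two containing $J(Z)$ would thus give a quadratic extension of $K'$ to which all orderings extend. A pythagorean field has no such extension.
\end{proof}

For the converse we need valuations with prescribed real behaviour.

\begin{lemma}\label{specialize}
Let $k$ be a Hilbertian field of characteristic $0$. Let $E\subseteq F\subseteq N$ be function fields in one variable over $k$. Then there is a discrete valuation $w$ on $N$, trivial on $k$, with the following properties.
\begin{enumerate}
\item $[Nw:Fw]=[N:F]$.
\item $E$ and $F$ have the same completion at $w$.
\item If $F\subseteq M\subseteq N$ and $M$ is real, then $Mw$ is real.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\varphi\in F$ transcendental over $k$ with $F=E(\varphi)$. Each of the finitely many real fields $M$ between $F$ and $N$ is generated over $k(\varphi)$ by an element with minimal polynomial $g_M(\varphi,Y)$, where $g_M\in k[X,Y]$. By the Artin--Lang theorem, there are a real closure $R_M$ of $k$ and an $x\in R_M$ such that $g_M(x,Y)$ has a simple root in $R_M$. This remains true for all $x$ in some closed interval $I_M$ of positive length.

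Choose a nonconstant $q\in k[X]$ that vanishes at the endpoints of all the $I_M$. For $m\in\mathbb N$, put $h=q'/q+mX$ and $\psi=h(\varphi)$. Between consecutive roots of $q$ in $R_M$, the function $h$ runs from $+\infty$ to $-\infty$. So it takes every value of $R_M$ on $I_M$. Since $F/E$ has finitely many intermediate fields, two values of $m$ give the same field $E(\psi)$, which then contains $\varphi$. We fix $m$ with $E(\psi)=F$.

As $k$ is Hilbertian, there are infinitely many $t\in k$ for which the valuation of $k(\psi)$ at $\psi=t$ has an extension $w_t$ to $N$ of residue degree $[N:k(\psi)]$. It is then the only extension, and it satisfies (1).

For $M$ as in (3), choose $x\in I_M$ with $h(x)=t$. By Hensel's lemma there is a $k$-embedding $M\to R_M(\!(\varepsilon)\!)$ with $\varphi\mapsto x+\varepsilon$. The induced valuation on $M$ has a real residue field and lies above $\psi=t$. So it is the restriction of $w_t$, and (3) holds.

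For all but finitely many $t$, the minimal polynomial of $\psi$ over $E$ has $w_t$-integral coefficients and unit discriminant. Its reduction has the simple root $t\in k$. By Hensel's lemma, $\psi$ lies in the completion of $E$. This gives (2).
\end{proof}

\begin{theorem}\label{mainII}
Let $E$ be a real function field over a Hilbertian field, and let $L$ be a proper finite extension of $K=E_\py$. Then $p(L)=3$ if $L/K$ satisfies $(*)$, and $p(L)=2$ otherwise.
\end{theorem}

\begin{proof}
By Corollary \ref{twothree} and Proposition \ref{necessary}, it remains to show that $(*)$ implies $p(L)\ge3$. Let $Z$ satisfy (a) and (b).

Finitely generated extensions of Hilbertian fields are Hilbertian. So $E$ is a function field in one variable over a Hilbertian field $k$. After replacing $E$ by a finite extension inside $K$, we may assume that $N=K\otimes_EN_0$, where $N_0/E$ is Galois with group $G$ and $i\in N_0$. Put $L_0=N_0^S$, $F_0=N_0^Z$ and $M_0=F_0L_0$. Then $L=K\otimes_EL_0$.

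We first enlarge $F_0$ so that its compositum with $L_0$ becomes nonreal. Let $\iota_1,\dots,\iota_m$ be the $F_0$-embeddings $M_0\to N_0$, with $\iota_1$ the inclusion. The group $Z$ permutes their indices as it permutes $Z/(Z\cap S)$. By \cite[Theorem 5.1]{GL}, some discrete valuation of $F_0$, trivial on $k$, splits completely in $N_0$. The completion of $F_0$ at this valuation contains $i$. By weak approximation, there is a $y\in M_0$ such that $\eta=-1-y^2$ has value $1$ at one extension of the valuation to $M_0$ and value $0$ at the others. For each $j$, some valuation of $N_0$ then gives $\iota_j(\eta)$ the value $1$ and the other $\iota_l(\eta)$ the value $0$. So these $m$ elements are independent modulo squares in $N_0$.

Choose $s_j$ with $s_j^2=\iota_j(\eta)$, and put $N_1=N_0(s_1,\dots,s_m)$. Then $N_1/F_0$ is Galois of degree $2^m|Z|$. Each $z\in Z$ therefore extends to $N_1$ by $s_j\mapsto\pm s_{z(j)}$, with any choice of signs. We identify $Z$ with the group of extensions in which all signs are $+$, and put $F=N_1^Z$. The field $FL_0=N_1^{Z\cap S}$ contains $y$ and $s_1$, so it is nonreal.

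Each $\tau\in J(Z)$ is still a real involution of $N_1$. Indeed, an ordering of $N_0^\tau$ gives a real involution $\tau'$ of $N_1$ that agrees with $\tau$ on $N_0$. We have $\tau'(s_j)=e_js_{\tau(j)}$ with signs $e_j=e_{\tau(j)}$. Since $\tau$ fixes no index, conjugation by a suitable element of $\gal(N_1/N_0)$ makes all these signs $+$. Thus $\tau$ is conjugate to $\tau'$.

Now apply Lemma \ref{specialize} to $E\subseteq F\subseteq N_1$. Put $\kappa=Ew=Fw$ and $\nu=N_1w$. Then $\nu/\kappa$ is Galois with group $Z$, and every element of $J(Z)$ is a real involution of $\nu$. In particular, $\kappa$ is real. The fields $L_0$ and $FL_0$ have the same completion. So $\lambda=L_0w$ equals $\nu^{Z\cap S}$ and is nonreal. By (a), we have $i\notin\lambda$.

We claim that $\nu\cap\kappa_\py=\kappa$. Otherwise this Galois $2$-extension of $\kappa$ contains a quadratic extension, to which all orderings of $\kappa$ extend. The corresponding subgroup of index two contains every real involution, contrary to (b). Thus $\nu$ and $\kappa_\py$ are linearly disjoint over $\kappa$, and $i\notin\lambda'=\lambda\kappa_\py$.

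We identify the completion of $E$ with $\kappa(\!(\varepsilon)\!)$, and that of $L_0$ with its unramified extension $\lambda(\!(\varepsilon)\!)$. The field $\kappa_\py(\!(\varepsilon)\!)$ is pythagorean, so $K$ embeds into it over $E$. Hence the embedding of $L_0$ extends to an embedding
\[L=K\otimes_EL_0\longrightarrow\lambda'(\!(\varepsilon)\!).\]
As $\lambda$ is nonreal, $\varepsilon$ is a sum of squares in $\lambda(\!(\varepsilon)\!)$. By density, some $\sigma\in\sum L_0^2$ has value $1$. Since $i\notin\lambda'$, this $\sigma$ is not a sum of two squares in $L$.
\end{proof}

\begin{corollary}\label{generic}
In Theorem \ref{mainII}, let $d=[L:K]$, and assume that the Galois closure of $L/K$ has group $S_d$ or $A_d$. Then $p(L)=3$ if some ordering of $K$ has at most $d-4$ extensions to $L$, and $p(L)=2$ otherwise.
\end{corollary}

\begin{proof}
We must show that $(*)$ holds if and only if some real involution moves at least four points of $G/S$.

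Suppose that none does, and that $Z$ satisfies (a) and (b). Since $J(Z)\ne\emptyset$, the set $Z/(Z\cap S)$ has exactly two points. The actions of $Z$ on this set and on $\{\pm i\}$ give two characters that equal $-1$ on $J(Z)$. They coincide by (b), and this contradicts (a).

Conversely, let $\tau$ be a real involution whose set $\Omega$ of moved points has at least four elements. After conjugating $\tau$, we may assume that $\Omega$ contains the coset $S$. The stabilizer of $i$ in $G$ acts faithfully on $G/S$. Its image contains $A_d$, since an alternating group has no subgroup of index two. Let $D$ be the subgroup of this stabilizer that consists of the even permutations supported in $\Omega$. Then $\tau$ normalizes $D$, and we put $Z=D\cup D\tau$. As $D$ is transitive on $\Omega$, the coset $D\tau$ meets $S$, which gives (a). The only subgroup of index two in $Z$ is $D$, and $\tau\in J(Z)\setminus D$. This gives (b).
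\end{proof}

\begin{example}
The polynomial $Y^5-Y-1$ has one real root $\theta$, and its Galois group over $\mathbb Q$ is $S_5$. Its group over the Galois $2$-extension $\mathbb Q(X)_\py$ of $\mathbb Q(X)$ still contains $A_5$. Hence
\[p\bigl(\mathbb Q(X)_\py(\theta)\bigr)=3,\qquad\text{whereas}\qquad p\bigl(\mathbb Q_\py(\theta)\bigr)=2.\]
So the bound in Theorem \ref{main} is attained by real fields.
\end{example}

\noindent
Remark: The Hilbertian subfield in Theorem \ref{mainII} is needed. By the proof of Corollary \ref{generic}, the extension of $\mathbb R(X)_\py$ defined by $Y^5-Y-X$ satisfies $(*)$. But every algebraic extension of $\mathbb R(X)$ has pythagoras number at most $2$, by a theorem of Witt \cite[Chapter 6, Corollary 3.4]{Pf}.

\section{A field of pythagoras number two admitting a finite extension of level four}

In this section we show that Theorem \ref{main}, and the inequality $p(L)\le p(K)+2$, fail when $p(K)=2$.

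Let $k=\mathbb Q(a,b)$ with indeterminates $a,b$. We consider fields $F\supseteq k$ in which $k$ is algebraically closed. For such a field, put
\[\widetilde F=F(\sqrt a,\sqrt b),\qquad F_e=F(\sqrt{-e})\quad\text{for }e\in\{1,a,b,ab\}.\]
Let $D(F)$ be the group of elements of $F^\times$ that are sums of two squares in $\widetilde F$. It contains the norm $\Nm(f)=f_1^2+ef_2^2$ of every $f=f_1+f_2\sqrt{-e}\in F_e^\times$. Let $U(F)$ be the set of orderings of $F$ in which $a<0$ or $b<0$. We call $F$ \textit{admissible} if $F_a$, $F_b$ and $F_{ab}$ are real and no element of $D(F)$ is negative at all orderings in $U(F)$.

\begin{lemma}\label{start}
The field $k$ is admissible.
\end{lemma}

\begin{proof}
The fields $k_a$, $k_b$ and $k_{ab}$ are clearly real. Let $g\in D(k)$. In $\mathbb R(\!(a)\!)(\!(b)\!)$, the element $g$ is a square times $\pm e$ for some $e\in\{1,a,b,ab\}$. The sign is $+$, because $g$ is positive in the ordering with $a,b>0$. Each such $e$ is positive in at least one of the other three orderings of $\mathbb R(\!(a)\!)(\!(b)\!)$.
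\end{proof}

\begin{proposition}\label{step}
Let $F$ be admissible, and let $V$ be one of the following affine quadrics over $F$.
\begin{enumerate}
\item $1+a(x_1^2+x_2^2)+b(x_3^2+x_4^2)=0$.
\item $x_1^2+x_2^2=c$, where $c\in\sum F^2$ is not a sum of two squares in $F$.
\end{enumerate}
Then $F(V)$ is admissible.
\end{proposition}

\begin{proof}
Put $c=1$ in case (1). The variety $V$ is smooth and geometrically integral. If $R$ is the real closure of $F$ at an ordering in $U(F)$, then $V(R)$ is nonempty and semialgebraically connected: it is a circle, a $3$-sphere, or the product of a circle and a plane. So every ordering in $U(F)$ extends to $F(V)$. In particular, $F(V)_e$ is real for $e\ne1$.

The coordinate ring $F[V]$ is factorial, with unit group $F^\times$. In case (1) this holds over every extension of $F$, since the Picard group of a smooth projective quadric of dimension $3$ is generated by the hyperplane section, and the section at infinity is integral. In case (2) the projective conic has no rational point, so all its closed points have even degree. It has a single point at infinity, of degree $2$, and divisors of degree zero on a conic are principal.

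Suppose that $g\in D(F(V))$ is negative at all orderings in $U(F(V))$. After multiplying by a square, we may assume that $g$ is a squarefree element of $F[V]$. Let $\pi$ be a prime factor of $g$, and let $\kappa$ be the quotient field of $F[V]/(\pi)$.

The $\pi$-adic valuation is unramified in $\widetilde F(V)$, where $g$ is a sum of two squares of value $1$. Hence $-1$ is a square in $\kappa(\sqrt a,\sqrt b)$. So $-e\in\kappa^2$ for some $e\in\{1,a,b,ab\}$. An ordering of $\kappa$ would make $e$ negative, and would lift to two orderings in $U(F(V))$ at which $g$ has opposite signs. Therefore $\kappa$ is nonreal.

Since $-e\in\kappa^2$, the divisor of $\pi$ splits over $F_e$ into two conjugate prime divisors, each with function field $\kappa$. These are principal on $V_{F_e}$. In case (1) this was noted above. In case (2) with $e=1$, the ring $F_1[V]$ is a Laurent polynomial ring in $x_1+x_2i$. In case (2) with $e\ne1$, the degree $[\kappa:F_e]$ is even, because $F_e$ is real and $\kappa$ is not. So the two points are linearly equivalent to a multiple of the divisor at infinity. In all cases we obtain an $f\in F_e[V]$ whose zero set is integral with function field $\kappa$, and such that
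\[\pi\in F^\times\cdot\Nm(f).\]

We claim that there is an $f_0\in F_e^\times$ such that $\Nm(f_0f)$ is positive at every ordering of $F(V)$. For $e=1$, take $f_0=1$. Let $e\ne1$. The projective closure of $V$ has a point over $F_e(\sqrt c)$, so the points of $V$ over this field are Zariski dense. Choose such a point $\xi$ with $f(\xi)\ne0$, and let $f_0$ be the trace of $f(\xi)$ from $F_e(\sqrt c)$ to $F_e$.

Let $R$ be a real closure of $F$ in which $e<0$, and let $\iota:F_e\to R$ be one of the two $F$-embeddings. If $\iota(f)$ changed sign on the connected manifold $V(R)$, its real zeros would have dimension $\dim V-1$ \cite[Section 4.5]{BCR}. They would then be Zariski dense in the zero set of $f$, and $\kappa$ would be real. So $\iota(f)$ does not change sign. As $c>0$ in $R$, the element $\iota(f_0)$ is a sum of one or two nonzero values of $\iota(f)$ on $V(R)$. Hence $f_0\ne0$, and $\iota(f_0f)\ge0$ on $V(R)$. Multiplying over the two embeddings gives $\Nm(f_0f)\ge0$ on $V(R)$. For real closures with $e>0$, this inequality is clear from the form of the norm. The claim now follows from the Artin--Lang theorem.

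We apply this to all prime factors of $g$, and multiply the resulting norms $\Nm(f)$ and $\Nm(f_0)$. We obtain
\[g=g_0n\quad\text{with }g_0\in F^\times,\ n\in D(F(V)),\]
and an element $n_0\in D(F)$ such that $nn_0$ is positive at every ordering of $F(V)$. In particular, $g_0\in D(F(V))$, so $\langle1,1,-g_0,-g_0\rangle$ is hyperbolic over $\widetilde F(V)$.

If this form is isotropic over $\widetilde F$, then $g_0\in D(F)$. Otherwise the subform theorem \cite[Chapter X, Theorem 4.5]{La} shows that, over $\widetilde F$, it contains a scalar multiple of the quadratic form defining the projective closure of $V$. In case (1) this is impossible, as that form has dimension $5$. In case (2) it means that the quaternion algebras $(-1,g_0)$ and $(-1,c)$ are isomorphic over $\widetilde F$, and so $cg_0\in D(F)$.

Thus one of $g_0n_0$ and $cg_0n_0$ lies in $D(F)$. Both have the same sign as $g$ at every ordering of $F(V)$. Since all orderings in $U(F)$ extend to $F(V)$, both are negative on $U(F)$. This contradicts the admissibility of $F$.
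\end{proof}

\begin{theorem}\label{counter}
There is a real field $K$ with $p(K)=2$ that has a biquadratic extension $\widetilde K$ of level $4$.
\end{theorem}

\begin{proof}
Let $K_1$ be the function field over $k$ of the quadric (1) in Proposition \ref{step}. We construct a chain $K_1\subseteq K_2\subseteq\cdots$ of countable fields. At step $n$ we consider one element $c\in\sum K_n^2$. If $c$ is a sum of two squares in $K_n$, put $K_{n+1}=K_n$. Otherwise let $K_{n+1}$ be the function field of $x_1^2+x_2^2=c$ over $K_n$. By a diagonal enumeration, we arrange that every sum of squares in every $K_n$ is considered at some step.

All the $K_n$ are admissible, by Lemma \ref{start} and Proposition \ref{step}. Their union $K$ is real, and $p(K)\le2$. The equation (1) shows that $-1$ is a sum of four squares in $\widetilde K$. By admissibility, $-1\notin D(K_n)$ for all $n$, so $-1$ is not a sum of two squares in $\widetilde K$. As levels are powers of $2$, we get $s(\widetilde K)=4$. By Theorem \ref{main}, $K$ is not pythagorean.
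\end{proof}

\begin{corollary}
For the field $K$ of Theorem \ref{counter}, we have $p(K(X))\ge5=p(K)+3$. Moreover, $K(\!(t)\!)$ has pythagoras number $2$, and its extension $\widetilde K(\!(t)\!)$ of degree $4$ has pythagoras number $5$.
\end{corollary}

\begin{proof}
By a theorem of Pfister, $p(K(X))\le4$ holds if and only if every finite nonreal extension of $K$ has level at most $2$. For a field $F$ of characteristic $0$, the number $p(F(\!(t)\!))$ equals $p(F)$ if $F$ is real, and $s(F)+1$ otherwise. Both facts can be found in \cite[Section 2]{BDGMZ}.
\end{proof}

\end{document}
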